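# Shock fluctuations and invariant measures for asymmetric exclusion in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar shocks in the asymmetric simple exclusion process on $\mathbb Z^2$ and $\mathbb Z^3$, driven along a coordinate axis. We show that every invariant measure that is homogeneous transverse to the drift is a mixture of Bernoulli measures and blocking measures. This extends Liggett's one-dimensional classification and answers, for this class of measures, a question of Bramson and Liggett.

The main step is to rule out stationary shocks, which we do by computing how a shock fluctuates. From two-sided Bernoulli data, the shock front has Gaussian fluctuations of order $t^{1/4}$ in two dimensions and $(\log t)^{1/2}$ in three. In two dimensions it converges to the Edwards–Wilkinson equation. This proves the $t^{1/4}$ law observed by Alexander, Cheng, Janowsky, and Lebowitz in 1992.

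## 1 Introduction

We consider the asymmetric simple exclusion process (ASEP) on $\mathbb Z^d$, with $d\in\{2,3\}$. Put $k=d-1$, write sites as $z=(x,y)\in\mathbb Z\times\mathbb Z^k$, and let $e=(1,0)$. We call $\mathbb Z\times\{y\}$ a *lane*. A particle at $z$ jumps to $z+e$ at rate $1+q$, to $z-e$ at rate $q$, and to each other neighbor at rate $\kappa$, provided that the target is empty. The parameters $q\ge0$ and $\kappa>0$ are arbitrary.

Two families of invariant measures are classical. The first consists of the Bernoulli measures $\nu_\rho$. The second consists of the *blocking measures* $\pi_h$, $h\in\mathbb R$. These are the product measures whose density at $(x,y)$ is $\big(1+(\frac q{1+q})^{x-h}\big)^{-1}$ if $q>0$, and $\min\{1,(x-h)^+\}$ if $q=0$.

On large scales the density solves the Burgers equation with flux $j(u)=u(1-u)$ in the direction $e$ [Rez91]. A shock between densities $\rho_-<\rho_+$ has velocity $v=1-\rho_--\rho_+$. The shocks with $v=0$ are thus candidates for further invariant measures. Liggett [Lig76] excluded them in one dimension. Their analogues for the KPZ equation are the V-shaped solutions, which Dunlap and Sorensen [DS24] excluded by showing that the shock location is not tight.

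In higher dimensions a shock is a surface, and transverse diffusion works against its fluctuations. Bramson and Liggett [BL05] asked whether every inhomogeneous extremal invariant measure must run from density $0$ to density $1$. They singled out the measures that are invariant under the translations orthogonal to a fixed vector. We settle the case in which this vector is the drift. Let $\mathcal I_\perp$ be the set of invariant measures that are also invariant under translations in $y$.

**Theorem 1.1.** *For $d\in\{2,3\}$, the extreme points of $\mathcal I_\perp$ are exactly the measures $\nu_\rho$, $\rho\in[0,1]$, and $\pi_h$, $h\in\mathbb R$.*

Let $(S_x\eta)(z)=\eta(z+xe)$. Choquet's theorem gives the following consequence.

**Corollary 1.2.** *If $\mu\in\mathcal I_\perp$ and $S_x\mu\to\nu_{\rho_\pm}$ as $x\to\pm\infty$, then either $\rho_-=\rho_+$ or $(\rho_-,\rho_+)=(0,1)$.*

No rate of convergence at infinity is assumed. We do not treat measures that lack transverse homogeneity, or drifts that are not parallel to an axis.

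### 1.1 Fluctuations of the shock

Fix $0<\rho_-<\rho_+<1$ and set
$$\delta=\rho_+-\rho_-,\qquad \chi=\rho_-(1-\rho_-)+\rho_+(1-\rho_+).$$
Construct $\eta_0^\pm\sim\nu_{\rho_\pm}$ from one family of independent uniform variables. Let $\eta_0$ equal $\eta_0^-$ on $\{x\le0\}$ and $\eta_0^+$ on $\{x>0\}$. We call this *step data*. We run the three processes under the coupling of Section 2.2, so that $\eta^-_t\le\eta_t\le\eta_t^+$. With $a=\eta-\eta^-$ and $b=\eta^+-\eta$, the shock location in lane $y$ is
$$X_t(y)=\min\Big\{x:\sum_{x'\le x}a_t(x',y)\ge\sum_{x'>x}b_t(x',y)\Big\}.$$

Let $p_t$ be the transition kernel of the walk on $\mathbb Z^k$ with generator $\kappa\Delta$, and put
$$\sigma(t)^2=\frac\chi\delta\int_0^tp_{2s}(0)\,ds\ \sim\ \frac\chi\delta\times\begin{cases}\sqrt{t/(2\pi\kappa)},&d=2,\\ (\log t)/(8\pi\kappa),&d=3.\end{cases}$$
The same integral stays bounded when $d\ge4$.

**Theorem 1.3.** *For step data, the following hold as $T\to\infty$.*

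1. *We have $(X_T(0)-vT)/\sigma(T)\Rightarrow\mathcal N(0,1)$.*
2. *If $d=2$, then $T^{-1/4}\big(X_{Tt}(\lfloor\sqrt T y\rfloor)-vTt\big)$ converges in finite-dimensional distributions to the solution of*
$$\partial_t\mathcal X=\kappa\,\partial_y^2\mathcal X+\sqrt{\chi/\delta}\;\dot W,\qquad\mathcal X(0,\cdot)=0,$$
*where $\dot W$ is space-time white noise.*
3. *If $d=3$ and finitely many lanes $y_i=y_i(T)$ satisfy $\log(1+|y_i-y_j|)/\log T\to\theta_{ij}$, then the variables $(X_T(y_i)-vT)/\sigma(T)$ converge to a centered Gaussian vector with covariances $(1-2\theta_{ij})^+$.*
4. *The shock is sharp on this scale: $\sum_{x\le X_T(0)}a_T(x,0)+\sum_{x>X_T(0)}b_T(x,0)=o(\sigma(T))$ in probability.*

This determines the long-time behavior of $\eta$ itself.

**Theorem 1.4.** *Let $\Phi$ be the standard normal distribution function. For step data and $r\in\mathbb R$, the law of $S_{\lfloor vT+r\sigma(T)\rfloor}\eta_T$ converges to $(1-\Phi(r))\nu_{\rho_-}+\Phi(r)\nu_{\rho_+}$.*

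### 1.2 Comparison with previous work

In one dimension, convergence to a mixture was proved in [ABL88], and Gaussian shock fluctuations with variance $(\chi/\delta)t$ in [FF94]. The corresponding results for the KPZ equation and the KPZ fixed point are in [DS24, DS25]. Invariant measures with finitely many lanes are studied in [ABBS21].

The exponent $1/4$ was found numerically in [ACJL92], in agreement with linearized fluctuating hydrodynamics; see [vB91]. For deterministic viscous conservation laws, the diffusive relaxation of a planar front goes back to [Goo89]. Equilibrium fluctuations of planar ASEP are logarithmically superdiffusive (see [Mou26]), and Theorem 1.3 shows that the shock has no such correction. We know of no earlier proof of these shock fluctuation laws, or of a classification of $\mathcal I_\perp$, for $d=2$ or $d=3$.

We take from [DS24] the strategy of placing the shock between two equilibrium solutions and showing that their height difference $N$ is not tight. Here $N$ solves a heat equation along the front, forced by the equilibrium fluctuations that run into the shock.

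The new difficulty is that particles overtake one another through neighboring lanes. Thus $N$ need not describe the shock: it also counts second class particles far from the front. In three dimensions their number per lane must be $o(\sqrt{\log t})$, which is far below hydrodynamic accuracy. We control them by showing that dilute second class particles obey a linear transport equation, with an error that is small relative to their own mass (Proposition 5.1).

Several tools are borrowed:

- The replacement estimates are quantitative versions of those in [KOV89, Rez91].
- The bilinear functionals in Sections 4 and 5 are of the type introduced by Bony [Bon87] and used by Varadhan for conservation laws; see [GP13].
- Local entropy production bounds in infinite volume go back to [Fri90].
- Hydrodynamics was used to shrink a disordered region in [BM02].
- The reduction in Section 6.3 follows ideas of [BLM02, BL05, ABBS21].

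### 1.3 Organization of the paper

Section 2 sets up the coupling and the basic estimates. Section 3 computes the fluctuations of $N$. Section 4 shows that shocks sharpen at a polynomial rate, and Section 5 treats the remaining dilute particles. Theorem 1.1 is proved in Section 6, and Theorems 1.3 and 1.4 in Section 7. Two technical proofs are in the appendix.

## 2 Preliminaries

### 2.1 Notational conventions

1. Constants may depend on $d,q,\kappa,\rho_\pm$ and on objects declared to be fixed. For a large parameter $n$, we set
$$\gamma=10^{-3},\qquad\tau=n^{1+\gamma},\qquad\varepsilon=n^{-5\gamma}.$$
We write $F\lesssim G$ for $F\le C(\log n)^CG$, and we omit integer parts of side lengths.
2. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-m})$ for every $m$, uniformly over the admissible initial data. By a union bound on a fine grid, our w.o.p. estimates hold simultaneously for all times and positions in any polynomial range. The exceptional events contribute negligibly to expectations.
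3. Let $K_s(y)\propto\exp(-\sqrt{1+|y/s|^2})$ be normalized to have sum one on $\mathbb Z^k$. Then $|\nabla K_s|\le Cs^{-1}K_s$ and $|\Delta K_s|\le Cs^{-2}K_s$. The far tails of $K_s$ and $p_t$ contribute superpolynomially small errors, which we discard.
4. We use the local central limit theorem and the standard bounds $p_t\le CK_{\sqrt\tau}$ for $t\in[\tau/2,\tau]$ and
$$\|p_t\|_2^2\le C(1+t)^{-k/2},\qquad\sum_y|\nabla p_t(y)|^2(1+t+|y|^2)^\theta\le C(1+t)^{\theta-1-k/2}\quad(0\le\theta\le1).\tag{2.1}$$
5. The microscopic current and the flux in the frame of the shock are
$$\mathsf j_z(\omega)=\omega(z)(1-\omega(z+e))+q(\omega(z)-\omega(z+e)),$$
$$f(u)=j(u)-vu-\rho_-\rho_+=(u-\rho_-)(\rho_+-u).$$
If $\bar\omega=\omega-\rho$, then
$$\mathsf j_z(\omega)=j(\rho)+(1-\rho+q)\bar\omega(z)-(\rho+q)\bar\omega(z+e)-\bar\omega(z)\bar\omega(z+e).\tag{2.2}$$
The characteristic speeds are $1-2\rho_\pm=v\mp\delta$.

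### 2.2 The coupling

Each transverse edge exchanges the values at its endpoints at rate $\kappa$, and each longitudinal edge does so at rate $q$. Each longitudinal edge is also *sorted* at rate $1$, meaning that the larger value is placed on the right. All processes use the same clocks. This coupling preserves order.

A discrepancy between two coupled processes is never created. Its $y$-coordinate is a walk with generator $\kappa\Delta$, and its $x$-coordinate jumps at bounded rate. It is annihilated only when an edge carrying two opposite discrepancies is sorted. This has three consequences.

- *Locality.* In time $t\ge n^c$, a discrepancy w.o.p. moves at most $Ct$ in $x$ and at most $\sqrt t\log n$ in $y$.
- *Contraction.* If the joint law is invariant under translations in $y$, then the expected number of discrepancies per lane is nonincreasing.
- The processes $\eta\vee\xi$ and $\eta\wedge\xi$ follow the exclusion dynamics, except that at each annihilation the first loses a particle and the second gains one.

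A *sandwich* is a coupled triple $\eta^-\le\eta\le\eta^+$ with $\eta_0^\pm\sim\nu_{\rho_\pm}$ and an otherwise arbitrary initial law. It is *homogeneous* if its law is invariant under translations in $y$. With $a$ and $b$ as before, set
$$a(t;r,r',y)=\sum_{vt+r<x\le vt+r'}a_t(x,y),$$
and define $b(t;r,r',y)$ likewise. When the sums are finite, put
$$A(t,r,y)=a(t;-\infty,r,y),\qquad B(t,r,y)=b(t;r,\infty,y),\qquad N=A-B.$$
The increments of $N$ in $r$ are the values of $\eta^+-\eta^-$. So $N$ is nondecreasing in $r$, vanishes at the shock location, and satisfies
$$\|N(t,r,y)-N(t,0,y)-\delta r\|_{L^2}\le C(1+|r|)^{1/2}.\tag{2.3}$$

The symmetry $\eta(x,y)\mapsto1-\eta(1-x,y)$ replaces $\rho_\pm$ by $1-\rho_\mp$ and interchanges $a$ and $b$. We therefore prove estimates only for $a$. When we restart a sandwich at time $t_0$, we translate it by $\lfloor vt_0\rfloor$. The remaining fractional offset affects none of the proofs.

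### 2.3 Known results

For a probability measure $\mu$ on configurations in a finite box or torus, define
$$\mathcal D_{z,z'}(\mu)=\sum_\omega\Big(\sqrt{\mu(\omega^{z,z'})}-\sqrt{\mu(\omega)}\Big)^2,\qquad\mathcal D(\mu)=\sum_{\text{edges }\{z,z'\}}\mathcal D_{z,z'}(\mu),$$
where $\omega^{z,z'}$ has the two values exchanged. Besides standard martingale inequalities and the martingale central limit theorem, we use the following facts.

**(F1)** [KL99, Appendix 1, Lemma 7.2]. There is $c_*>0$ such that, for ASEP on any discrete torus and any function $V$,
$$\log\mathbb E_{\nu_{1/2}}\exp\int_0^tV(\omega_{t'})\,dt'\le t\sup_\mu\{\mu[V]-c_*\mathcal D(\mu)\}.$$

**(F2)** [CLO01, Lemma 4.3]. For the process stationary under $\nu_\rho$, with generator $L$,
$$\mathbb E\Big(\int_0^TV_t(\omega_t)\,dt\Big)^2\le C\int_0^T\sup_{F\text{ local}}\{2\nu_\rho[V_tF]+\nu_\rho[F\,LF]\}\,dt.$$

**(F3)** [Yau96, CMR02]. Let $\mu$ be supported on the configurations with a given number of particles in a cube of side $\ell$. Its entropy relative to the uniform measure on these configurations is at most $C\ell^2\mathcal D(\mu)$, uniformly in the number of particles.

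**(F4)** [Lig85, Section VIII.3]. Every translation-invariant stationary measure is a mixture of the $\nu_\rho$. Consider Liggett's basic coupling, in which opposite discrepancies can annihilate across any edge. A stationary coupled measure is supported on ordered pairs if its annihilation rate is zero. This is always the case if it is translation invariant.

### 2.4 Approximate conservation laws

Let $u_t(z)$ be the average of $\eta_t$ over the cube of side $\ell_0=n^{1/100}$ with corner $z$. In a sandwich, w.o.p. $\rho_--\varepsilon\le u\le\rho_++\varepsilon$, and hence
$$|f(u)|\le f(u)+C\varepsilon.\tag{2.4}$$
Let $\xi$ be a coupled process with $\xi_0\sim\nu_\lambda$. To the processes $\omega=\eta,\ \xi,\ \eta\vee\xi,\ \eta\wedge\xi$ we associate the fields $U=u,\ \lambda,\ u\vee\lambda,\ u\wedge\lambda$, respectively. The next lemma is proved in the appendix.

**Lemma 2.1.** *The following hold w.o.p.*

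1. *The averages of $\omega-U$ and $\mathsf j(\omega)-j(U)$ over a space-time cube of side $n^{1/10}$ are $O(\varepsilon)$.*
2. *For $w\in\mathbb Z^d$ with $|w|\le\sqrt n$,*
$$\int_0^{2\tau}\sum_{|x|\le3\tau}\sum_yK_{\sqrt\tau}(y)\big(u_t(z)-u_t(z+w)\big)^2dt\lesssim\tau|w|^2+\varepsilon\tau^2.$$

Fix a smooth probability density $\phi$, supported in $[-1,1]$ and positive in the interior. Let $\phi_\ell=\ell^{-1}\phi(\cdot/\ell)*\mathbf 1_{[-1/2,1/2]}$, whose integer translates sum to one. For $n^{0.45}\le\ell\le s\le n^{0.6}$ and $t\ge2\ell$, define
$$\hat F(t,r,y)=\int\sum_{x',y'}\phi_\ell(t-t')\,\phi_\ell(r+vt'-x')\,K_s(y-y')\,F_{t'}(x',y')\,dt'.$$

**Lemma 2.2.** *There are fields $J[\omega]$ such that w.o.p. $\hat\omega=\hat U+O(\varepsilon)$, $J[\omega]=\widehat{f(U)}+O(\varepsilon)$, and, for $\omega=\eta$ or $\xi$,*
$$\partial_t\hat\omega+\partial_rJ[\omega]=\kappa\Delta_y\hat\omega+O(n^{-1.1}).$$
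*This relation holds with $\le$ for $\eta\vee\xi$, and with $\ge$ for $\eta\wedge\xi$.*

*Proof.* Apply Dynkin's formula with the mollifying kernel as test function. This gives the relation with
$$J[\omega]=\int_{r-1}^r\widehat{\mathsf j(\omega)}\,dr'-v\hat\omega-\rho_-\rho_+$$
and a martingale error. Annihilations contribute with the stated signs. The martingale has bracket at most $C\ell^{-4}s^{-k}\le Cn^{-2.25}$ and jumps at most $C\ell^{-3}s^{-k}$, so Freedman's inequality bounds it by $n^{-1.1}$ w.o.p.

Replacing the kernel by its averages on cubes of side $n^{1/10}$ changes it by $O(n^{1/10}/\ell)$ in $L^1$. The two approximations thus follow from Lemma 2.1(1). ∎

**Lemma 2.3.** *Let $0\le t'\le t\le\tau\log n$ and $\ell=n^{0.45}$, and put*
$$F(r)=\int_{t'}^t\sum_{x',y'}p_{t-t''}(y-y')\,\phi_\ell(r+vt''-x')\,f(u_{t''}(x',y'))\,dt''.$$
*In any sandwich, w.o.p., for $r<r'$ with $|r|,|r'|\le\tau\log^2n$,*
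$$a(t;r,r',y)=p_{t-t'}*a(t';r,r',\cdot)(y)+F(r)-F(r')+O(n^{1-3\gamma}).\tag{2.5}$$
*The same holds for $b$ with $-F$ in place of $F$. If $a_0=0$ on $\{x\le-\tau\}$, then w.o.p.*
$$\begin{aligned}A(t,r,y)&=p_{t-t'}*A(t',r,\cdot)(y)-F(r)+O(n^{1-3\gamma})\\&\le p_{t-t'}*A(t',r,\cdot)(y)+Cn^{1-3\gamma}.\end{aligned}\tag{2.6}$$

*Proof.* Smooth the indicator of $(r,r']$ with $\phi_\ell$, at a cost $O(\ell)$. Apply Dynkin's formula to $a$, with this function in the moving frame, times $p_{t-t''}(y-\cdot)$, as test function. The transverse drift cancels. By (2.1) the martingale has bracket $\lesssim\tau$, and its jumps are bounded, so it is $\lesssim\sqrt\tau$ w.o.p.

Lemma 2.1(1), applied to $\eta$ and $\eta^-$, replaces the longitudinal drift by $F(r)-F(r')$. The error is $\lesssim\varepsilon\tau+n^{1/10}(\sqrt\tau+\tau/\ell)$. This proves (2.5).

For (2.6), take the left endpoint to be $-\tau\log^2n$, which by locality no $a$-particle approaches. The inequality follows from (2.4). ∎

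## 3 Fluctuations of the height difference

**Proposition 3.1.** *Consider a homogeneous sandwich with $a_0=0$ to the left, and $b_0=0$ to the right, of some deterministic slab. For each $(T,y_0)$ there is a decomposition*
$$N(T,0,y_0)=p_T*N(0,0,\cdot)(y_0)+\Xi+M+\tilde M+\mathcal E,$$
*where $\Xi$ depends only on the initial data and $M,\tilde M$ are terminal values of martingales. The following hold uniformly over such sandwiches.*

1. *$\|\mathcal E\|_{L^2}\le C(1+\sigma(T))^{1/2}$ and $\|\Xi\|_{L^2}+\|M\|_{L^2}\le C(1+\sigma(T))$.*
2. *The bracket of $\tilde M$ is at most $C\int_0^T\sum_y|\nabla p_{T-t}(y-y_0)|^2(A+B)(t,0,y)\,dt$.*
3. *The conditional law of $M/\sigma(T)$ given the initial data converges in probability to a nondegenerate Gaussian law.*
4. *For step data, take finitely many points $(T_i,y_i)$ with $T_i\le CT$, and set*
$$c_{ij}=\frac\chi\delta\int_0^{T_i\wedge T_j}p_{T_i+T_j-2t}(y_i-y_j)\,dt.$$
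*If the ratios $c_{ij}/\sigma(T)^2$ converge, then the variables $(\Xi^i+M^i)/(\delta\sigma(T))$ converge to the centered Gaussian vector with these limiting covariances.*

*Proof. Step 1: the decomposition.* Let $\Lambda$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Write $h=T-t$, $w=(1+h)^{3/4}$, and $g_t=p_h(\cdot-y_0)$. We use cutoffs that follow the incoming characteristics:
$$\Lambda_t^-(x)=\Lambda\Big(\frac{x-vt+\delta h}w\Big),\qquad\Lambda^+_t(x)=\Lambda\Big(\frac{vt+\delta h-x}w\Big).$$
With $\psi^-=\mathbf 1_{x\le vt}-\Lambda^-$ and $\psi^+=\mathbf 1_{x>vt}-\Lambda^+$, we have
$$Y:=\eta-\Lambda^-\eta^--\Lambda^+\eta^+=(\psi^-\eta^-+\psi^+\eta^+)+(a\mathbf 1_{x\le vt}-b\mathbf 1_{x>vt}).\tag{3.1}$$

Apply Dynkin's formula to $\sum_zg_t(y)Y_t(z)$. The transverse drift cancels against $\partial_tg$, and longitudinal jumps of $\eta$ have no effect. The drift is therefore
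$$-\sum_\pm\sum_zg_t(y)\big[\partial_t\Lambda^\pm\,\eta^\pm+\nabla_x\Lambda^\pm\,\mathsf j(\eta^\pm)\big](z),\tag{3.2}$$
which involves only the equilibrium processes.

Let $M$ and $\tilde M$ be the martingales produced by transverse exchanges in the two bracketed terms of (3.1). This gives (2). With $\bar\eta^\pm=\eta^\pm-\rho_\pm$, let
$$\Xi=\sum_zg_0(\psi_0^-\bar\eta_0^-+\psi^+_0\bar\eta_0^+).$$
Since $j(\rho_+)-j(\rho_-)=v\delta$, we have $\mathbb EN(T,0,y_0)-\mathbb EN(0,0,y_0)=\delta(\lfloor vT\rfloor-vT)$. Also $\psi_T^\pm$ is supported on $O(1)$ sites. Hence, up to a bounded term, $\mathcal E$ is the sum of the longitudinal martingale and the centered time integral of (3.2).

*Step 2: the error.* The longitudinal martingale has variance at most $C\int(1+h)^{-k/2}w^{-1}dh\le C$.

Insert (2.2) into (3.2). The cutoffs move at the characteristic speeds, so the coefficient of the linear term is $O(g_t/(1+h))$, supported on $O(w)$ values of $x$. The times with $1+h\in[H,2H]$ therefore contribute at most $CH^{3/8-k/4}$ in $L^2$.

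The quadratic term is $V_t=\sum_z\alpha_t(z)\bar\eta^\pm(z)\bar\eta^\pm(z+e)$, where $\|\alpha_t\|_2^2\le CH^{-k/2-3/4}$. Let $L_\perp$ be the generator of the transverse exchanges and $F_t=(H^{-1}-L_\perp)^{-1}V_t$. Write $V_t=H^{-1}F_t-L_\perp F_t$. Apply Cauchy–Schwarz to the first term and (F2) to the second. The second moment of the integral over this time block is then at most $C\int\nu_{\rho_\pm}[V_tF_t]\,dt$.

The two factors of $V_t$ lie in different hyperplanes, so under $L_\perp$ they move as independent walks. Hence
$$\nu_{\rho_\pm}[V_tF_t]\le\|\alpha_t\|_2^2\int_0^\infty e^{-t'/H}\|p_{t'}\|_2^2\,dt'\le CH^{-k/2-1/4}.$$
This block again contributes at most $CH^{3/8-k/4}$ in $L^2$. Summing over dyadic $H$ gives $C(1+T)^{1/8}$ if $d=2$ and $C$ if $d=3$. This is the bound on $\mathcal E$.

*Step 3: the Gaussian part.* For two points, put $h=T_i\wedge T_j-t$. The functions $\psi^-$ and $\psi^+$ have disjoint supports, and
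$$\sum_x\psi^{i,\pm}\psi^{j,\pm}=\delta h+O((1+h)^{3/4}).$$
At each time, $\eta^\pm_t$ is Bernoulli. By the law of large numbers in $x$, the joint bracket of $M^i$ and $M^j$ equals
$$\delta\chi\int_0^{T_i\wedge T_j}h\cdot2\kappa\sum_{\text{edges}}\nabla g^i_t\,\nabla g^j_t\,dt,$$
up to an $L^1$ error at most $C\int_0^{CT}(1+h)^{-1/4-k/2}dh=o(\sigma(T)^2)$.

Now $2\kappa\sum\nabla g^i\nabla g^j=\partial_t\sum_yg^ig^j$. Integrating by parts, the last display equals
$$\delta^2c_{ij}-\delta\chi\,(T_i\wedge T_j)\sum_yg_0^ig_0^j.$$
For a single point this is asymptotic to $\delta^2\sigma^2/2$ if $d=2$ and to $\delta^2\sigma^2$ if $d=3$. The jumps are bounded, so the martingale central limit theorem gives (3).

For step data, $\Xi^i$ is a sum of independent bounded variables, and its covariances cancel the subtracted term up to $o(\sigma^2)$. This proves (4). The same computations give the remaining bounds in (1). ∎

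## 4 Sharpening of shocks

For a field $F$, write
$$\langle F\rangle=\frac1{n\tau}\int_0^\tau\sum_{|x-vt|\le4n}\sum_yK_{\sqrt\tau}(y)F_t(x,y)\,dt.$$
If $\langle|f(u)|\rangle$ is small, then the density is usually near $\rho_-$ or $\rho_+$. We show that the two phases must then be in the correct order.

**Lemma 4.1.** *Fix $C_0$. In any sandwich the following holds w.o.p. If $\langle|f(u)|\rangle\le C_0n^{-\gamma}$, then for all $|r|\le3n$,*
$$\frac1\tau\int_{\tau/4}^{\tau/2}\sum_yK_{\sqrt\tau}(y)\min\{a(t;-3n,r,y),\,b(t;r,3n,y)\}\,dt\lesssim n^{1-\gamma/8}.\tag{4.1}$$

*Proof.* Mollify with $\ell=n^{0.45}$ and $s=n^{1/2+\gamma/4}$. Averages of mollified fields will be over $t\in[\tau/8,3\tau/4]$, $|r|\le3n$, and $y\sim K_{\sqrt\tau}$.

*Step 1: the phase is nearly constant on the mollification window.* Lemma 2.1(2) gives
$$\langle(u-u(\cdot+w))^2\rangle\lesssim|w|^2/n+n^{-4\gamma}.\tag{4.2}$$
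Let $[u]$ be the element of $\{\rho_-,\rho_+\}$ nearest to $u$. Then $|u-[u]|\le C|f(u)|$, and
$$|[u]-[u']|\le C\big((u-u')^2+|f(u)|+|f(u')|\big).$$
A transverse displacement $w$ with $|w|\lesssim s$ is a sum of $\lesssim n^{3\gamma/4}$ steps of length at most $n^{(1-\gamma)/2}$. Each step changes $[u]$ by $\lesssim n^{-\gamma}$ on average. So $\langle|u-u(\cdot+w)|\rangle\lesssim n^{-\gamma/4}$.

By (4.2), a longitudinal displacement of size $O(\ell)$ costs $\lesssim n^{-2\gamma}$. For a time displacement of size $O(\ell)$, first replace $u$ by its average over a cube of side $n^{0.475}$, which also costs $\lesssim n^{-2\gamma}$. Each edge rings $O(\ell)$ times w.o.p., so this average changes by $O(\ell n^{-0.475})$.

Finally, $\hat a\hat b=\widehat{f(u)}+(\widehat{u^2}-\hat u^2)+O(\varepsilon)$. Thus the average of $\hat a\hat b$ is $\lesssim n^{-\gamma/4}$.

*Step 2: an interaction functional.* Let $\xi$ have density $(\rho_-+\rho_+)/2$, and set
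$$\zeta_\pm=\widehat{(\eta-\xi)^\pm},\qquad J_+=J[\eta\vee\xi]-J[\xi],\qquad J_-=J[\xi]-J[\eta\wedge\xi].$$
Lemma 2.2 and the bound on $\Delta K_s$ give $\partial_t\zeta_\pm+\partial_rJ_\pm\le Cn^{-1-\gamma/2}$ and $J_-\ge-C\varepsilon$. Evaluating at $u=\rho_\pm$, we also find that, up to errors $O(\widehat{|f(u)|}+\varepsilon)$,
$$\zeta_+=\hat a/2,\qquad J_+=-\delta\hat a/4,\qquad\zeta_-=\hat b/2,\qquad J_-=\delta\hat b/4.$$

For fixed $y$, define the following integrals over $-3n<r<r'<3n$:
$$\Theta=\iint(r+3n)\zeta_+(r)\zeta_-(r'),\qquad I=\iint\hat a(r)\hat b(r').$$
Integration by parts gives
$$\begin{aligned}\partial_t\Theta&\le\iint J_+(r)\zeta_-(r')+\int(r+3n)\big[\zeta_+J_--J_+\zeta_--\zeta_+J_-(3n)\big]dr+Cn^{2-\gamma/2}\\&\le-\frac\delta8I+Cn\int\big(\hat a\hat b+\widehat{|f(u)|}+\varepsilon\big)dr+Cn^{2-\gamma/2}.\end{aligned}$$
Since $0\le\Theta\le Cn^3$, Step 1 shows that the average of $I$ is $\lesssim n^{2-\gamma/4}$.

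For each $r$, we have $\min\{\int_{-3n}^r\hat a,\int_r^{3n}\hat b\}\le\sqrt I$. Up to $O(\ell)$, these two integrals are the mollifications in $(t,y)$ of the two masses in (4.1). Concavity of the minimum completes the proof. ∎

Call a sandwich *$n$-confined* if $a_0=0$ on $\{x\le-2n\}$ and $b_0=0$ on $\{x\ge2n\}$.

**Proposition 4.2.** *In an $n$-confined sandwich, w.o.p., for $\tau\le t\le\tau\log n$ and $|r|\le3n$,*
$$A(t,r,y)\le p_t*[N(0,r,\cdot)^+](y)+n^{1-\gamma/9}.$$

*Proof.* By (2.6) and translation, it suffices to treat $t=\tau$ and $y=0$, with an error $\lesssim n^{1-\gamma/8}$.

Apply (2.6) on $[0,\tau]$. Since $A\ge0$ and $A(0,r,\cdot)\le7n$ for $|r|\le5n$, we get $F(r)\le Cn$. Average this over $r$, and over the terminal lane with weight $K_{\sqrt\tau}$. Using (2.4) and $p_t*K_{\sqrt\tau}\ge cK_{\sqrt\tau}$ for $t\le\tau$, we obtain $\langle|f(u)|\rangle\le Cn^{-\gamma}$.

Also by (2.6), $A(t,-3n,\cdot)$ and $B(t,3n,\cdot)$ are $O(n^{1-3\gamma})$. Hence (4.1) holds with $\min\{A,B\}(t,r,y)$ as the integrand.

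The flux terms in the formulas for $A$ and $B$ are equal, so
$$N(t',r,\cdot)=p_{t'}*N(0,r,\cdot)+O(n^{1-3\gamma}).$$
Now insert $A=N^++\min\{A,B\}$ into the right side of (2.6), and average over $t'\in[\tau/4,\tau/2]$. Jensen's inequality and $p_{\tau-t'}\le CK_{\sqrt\tau}$ give the result. ∎

## 5 Transport of dilute second class particles

Where $a$ is small, it should travel toward the shock with relative speed $\delta$. For $\beta\in(0,\gamma]$, set
$$\mathsf e_\beta(n)=n^{\beta/10}\ \text{ if }d=2,\qquad\mathsf e_\beta(n)=n^{-\beta/50}\ \text{ if }d=3.$$
For a function $\Lambda$ of two variables, write $\bar a_t[\Lambda]=\sum_x\Lambda\big(\frac tn,\frac{x-vt}n\big)\mathbb Ea_t(x,0)$.

**Proposition 5.1.** *Fix $\beta\in(0,\gamma]$ and a compact rectangle $Q\subset[0,\infty)\times\mathbb R$. Fix a smooth function $\Lambda$ on $[t_1,t_2]\times\mathbb R$ that vanishes for large positive $r$, with $\partial_r\Lambda$ supported in the interior of $Q$. Consider a homogeneous sandwich with $\mathbb EA(0,0,0)<\infty$, and put*
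$$a_t^Q=\sum_{x:\,(t,x-vt)\in nQ}a_t(x,0),\qquad\mathsf A=\sup_t\mathbb Ea_t^Q.$$
*If $\sup_ta_t^Q\le n^{1-\beta}$ w.o.p., then*
$$\bar a_{nt_2}[\Lambda]-\bar a_{nt_1}[\Lambda]=\frac1n\int_{nt_1}^{nt_2}\bar a_t[\partial_t\Lambda+\delta\partial_r\Lambda]\,dt+O\big(n^{-\beta/50}\mathsf A+\mathsf e_\beta(n)\big).$$

*Proof.* Put $\bar\eta=\eta-\rho_-$ and $c_t(x)=\mathbb E[\bar\eta_t(x,0)\bar\eta_t(x+1,0)]$, and note that $\mathbb E\bar\eta=\mathbb Ea$. By (2.2) and Taylor expansion, it suffices to prove that, for a fixed rectangle $Q'$ in the interior of $Q$,
$$\frac1n\int\sum_{x:\,(t,x-vt)\in nQ'}|c_t(x)|\,dt\le C\big(n^{-\beta/50}\mathsf A+\mathsf e_\beta(n)\big).\tag{5.1}$$

*Step 1: the particles do not cluster.* Let $\ell_*=\sqrt n/\log^2n$, and mollify with $\ell=s=10\ell_*$. Let $\theta=n^{-\beta/3}$. Construct $\xi\ge\eta^-$ of density $\lambda=\rho_-+\theta$ by adding independent particles at time zero. Set
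$$\zeta=\widehat{(\eta-\xi)^+}\le\hat a,\qquad J_a=J[\eta]-J[\eta^-],\qquad J_\zeta=J[\eta\vee\xi]-J[\xi].$$
Since $f(\rho_-+w)=w(\delta-w)$, Lemma 2.2 gives
$$J_\zeta\le(\delta-2\theta)\zeta+C\varepsilon,\qquad J_a-J_\zeta\ge(\delta-\theta)(\hat a-\zeta)-C\varepsilon,\qquad\theta\zeta-C\varepsilon\le\hat a-\zeta\le2\theta.$$
Consequently
$$J_a\zeta-\hat aJ_\zeta\ge\theta^2\zeta^2-C\varepsilon\hat a,\qquad\hat a^2\le\zeta^2+4\theta\hat a.\tag{5.2}$$

Let $\vartheta(t,r)$ be the dilation by $n$ of a smooth cutoff that is supported in the interior of $Q$ and equals $1$ near $Q'$. We have $|J_a|+|J_\zeta|\le C(\hat a+\varepsilon)$ and $|\Delta_y\hat a|+|\Delta_y\zeta|\lesssim\hat a/n$. So both $\partial_t(\vartheta\hat a)+\partial_r(\vartheta J_a)$ and $\partial_t(\vartheta\zeta)+\partial_r(\vartheta J_\zeta)$ are at most a function $g$ with
$$0\le g\lesssim\big(n^{-1}(\hat a+\varepsilon)+n^{-1.1}\big)\mathbf 1_{\operatorname{supp}\vartheta}.$$
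The hypothesis and homogeneity give $\int g\,dr\lesssim n^{-\beta}$ w.o.p. Moreover,
$$\frac d{dt}\iint_{r<r'}(\vartheta\hat a)(r)(\vartheta\zeta)(r')\le-\int\vartheta^2(J_a\zeta-\hat aJ_\zeta)\,dr+2\int g\,dr\int\vartheta\hat a\,dr.$$
Integrate in time, use (5.2), and take expectations. We obtain
$$\mathbb E\iint\vartheta^2\hat a^2\,dr\,dt\lesssim(\theta^{-2}n^{-\beta}+\theta)\,n\mathsf A+n^{-10}\lesssim n^{1-\beta/3}\mathsf A+n^{-10}.\tag{5.3}$$

*Step 2: entropy bounds.* A superscript $E$ denotes the average over a cube $E$. Let $E$ have side $\ell_*$. By locality, its $a$-particles stay within distance $\ell_*$ of it for a time $c\ell_*$. Hence w.o.p. $a_t^E\le C\hat a(t,r,y)$ whenever $(\lfloor vt+r\rfloor,y)\in E$. Also
$$\mathbb E(\bar\eta^E)^2\le2\mathbb E(a^E)^2+C\ell_*^{-d}.$$
By (5.3), the space-time average of $\mathbb E(\bar\eta^E)^2$ over a neighborhood of $nQ'$ is therefore $\lesssim\mathsf h$, where
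$$\mathsf h=n^{-1-\beta/3}\mathsf A+n^{-d/2}.$$

Cover the region in (5.1) by finitely many space-time cubes of side $cn$, with $c$ small, and apply Lemma A.1 to the double of each. Let $H(t)$ be the entropy, relative to $\nu_{\rho_-}$, of the law of $\eta_t$ in such a doubled spatial cube. Let $D(t)$ be the value of $\mathcal D$ at this law. The lemma gives
$$\int H(t)\,dt\lesssim n^{d+1}\mathsf h,\qquad\int D(t)\,dt\lesssim n^d\mathsf h.\tag{5.4}$$

*Step 3: replacement on a small scale.* Let $\ell'=n^{\beta/20}$ and $\theta'=(\ell')^{-1/2}$. Let $E,E'$ be disjoint adjacent cubes of side $\ell'$, in fixed positions next to $z$. A pair in $E\times E'$ can be moved to $(z,z+e)$ by $O(\ell')$ nearest-neighbor transpositions. Each transposition changes the expectation of a bounded function by at most $C\mathcal D_{z',z''}^{1/2}$. By (5.4), replacing $c_t$ by $\mathbb E[\bar\eta^E\bar\eta^{E'}]$ has an average absolute error $\lesssim\ell'\sqrt{\mathsf h/n}$.

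Now expand $\bar\eta=a+\bar\eta^-$. The term with two factors $\bar\eta^-$ has mean zero. Also $|(\bar\eta^-)^E|\le\theta'$ w.o.p., because $d\ge2$. Thus
$$|\mathbb E[\bar\eta^E\bar\eta^{E'}]|\le\mathbb E\big[(a^E)^2+(a^{E'})^2+\theta'(a^E+a^{E'})\big]+n^{-10}.$$
On the same event, $(a^E)^2\le((\bar\eta^E-\theta')^+)^2+4\theta'a^E$.

By the entropy inequality and Hoeffding's inequality, $|E|\,\mathbb E((\bar\eta^E-\theta')^+)^2$ is at most the relative entropy in $E$, plus $n^{-10}$. Relative entropy with respect to a product measure is superadditive. So (5.4) shows that the average of $\mathbb E((\bar\eta^E-\theta')^+)^2$ is $\lesssim\mathsf h$.

The left side of (5.1) is therefore
$$\lesssim\ell'\sqrt{n\mathsf h}+n\mathsf h+\theta'\mathsf A\lesssim n^{\beta/20-\beta/6}\sqrt{\mathsf A}+n^{\beta/20+1/2-d/4}+n^{-\beta/40}\mathsf A.$$
Since $\sqrt{\mathsf A}\le1+\mathsf A$, this proves (5.1). ∎

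## 6 Stationary shocks

**Proposition 6.1.** *Suppose that $v=0$. There is no time-stationary homogeneous sandwich such that $\mathbb Ea_0(x,0)\to0$ as $x\to-\infty$ and $\mathbb Eb_0(x,0)\to0$ as $x\to+\infty$.*

In Sections 6.1 and 6.2 we assume that such a sandwich exists, and extend it to all $t\in\mathbb R$. The masses $A$ and $B$ could be infinite, so we work with
$$m_R(t,y)=a(t;-R,0,y).$$

### 6.1 Sublinear growth

**Lemma 6.2.** *There are a deterministic $\alpha\in(0,\gamma)$ and an almost surely finite $Z$ such that*
$$m_R(t,y)\le(Z+R^{1/2}+|t|^{1/2}+|y|)^{2-2\alpha}\qquad\text{for all }R\ge1,\ t\le0,\ y\in\mathbb Z^k.$$

*Proof.* By stationarity, $\mathbb E\mathsf j_z(\eta)$ does not depend on $z$, so it equals $j(\rho_-)$. Lemma 2.1(1) and (2.4) then show that
$$\text{the average of }\mathbb E|f(u)|\text{ over any cube of side }n^{1/10}\text{ is }O(\varepsilon).\tag{6.1}$$
Hence the hypothesis of Lemma 4.1 fails with probability $O(n^{-4\gamma})$. Taking $r=-n$ there and using stationarity gives
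$$\mathbb E\min\{m_{2n}(0,0)-m_n(0,0),\ b(0;-n,0,0)\}\lesssim n^{1-\gamma/8}.$$

Restrict $n$ to powers of two. By Borel–Cantelli, this minimum is eventually at most $n^{1-\gamma/9}$. Moreover $m_n(0,0)+b(0;-n,0,0)\sim\delta n$. So, for large $n$,
$$m_n(0,0)\le\delta n/2\quad\Longrightarrow\quad m_{2n}(0,0)\le m_n(0,0)+n^{1-\gamma/9}\le\delta n.$$
The condition on the left holds infinitely often, because $m_n(0,0)/n\to0$ in probability. It therefore holds eventually, and $m_n(0,0)=O(n^{1-\gamma/9})$ almost surely.

We now spread this bound over a parabolic neighborhood. Fix a large constant $C_1$, and apply (2.5) to the window $(-C_1n,0]$ between times $-2n$ and $0$. By (6.1), both flux terms are $O(\varepsilon n)$ in $L^1$. Hence, almost surely,
$$p_{2n}*m_{C_1n}(-2n,\cdot)(0)=O(n^{1-\gamma/9}).$$

Next delete the $a$-particles in $\{x\le-C_1n\}$ at time $-2n$, and use locality and (2.6). W.o.p., for $-n\le t\le0$ and $|y|\le\sqrt n$,
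$$m_n(t,y)\le p_{t+2n}*m_{C_1n}(-2n,\cdot)(y)+Cn^{1-3\gamma}.$$
If $c$ is small, the local central limit theorem gives $p_{t+2n}(y-y')\le n^{\gamma/20}p_{2n}(y')$ for $|y'|\le c\sqrt{n\log n}$. The other lanes carry weight at most $n^{-c'}$, and $m_{C_1n}\le C_1n$ in each of them.

Thus there is $\alpha>0$ such that eventually $m_n(t,y)\le n^{1-2\alpha}$ throughout this neighborhood. The lemma follows since $m_R$ increases with $R$. ∎

### 6.2 The tails of the shock

Let $G_n(t,y)$ be the event that
$$m_R(t',y')\le\big(n^{(1+\alpha)/2}+R^{1/2}+|t-t'|^{1/2}+|y-y'|\big)^{2-2\alpha}\quad\text{for all }R\ge1,\ t'\le t-n,\ y'.$$
This event is determined at time $t-n$ and increases with $n$. For large $n$, the triangle inequality gives
$$G_n(t,y)\subset G_{4n}(t',y')\qquad\text{if }|t-t'|\le n\text{ and }|y-y'|\le\sqrt n\log n.\tag{6.2}$$
Define
$$\mathsf m(R,n)=\mathbb E[a(0;-2R,-R,0);\,G_n(0,0)],$$
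and set $\beta=\alpha^2/2$ in this subsection.

**Lemma 6.3.** *For every $L\ge1$ there is $C_L$ such that $\mathsf m(R,LR)\le C_L\mathsf e_\beta(R)$ for all $R\ge1$.*

*Proof.* Fix $\Gamma\ge16$ with $40\Gamma^{-\beta}\le1/2$. We may assume that $L\ge10\Gamma/\delta$ and that $R$ is large. Put $n=LR$.

*Step 1: removing the bad lanes.* At time $-4n$, define $\tilde\eta(x,y)=\eta(x,y)$ if $G_{4n}(0,y)$ holds and $x>-C_1n$. Otherwise put $\tilde\eta(x,y)=\eta^-(x,y)$. This modification is adapted, and it starts a homogeneous sandwich with $\tilde a\le a$.

Initially $\tilde A(-4n,0,y)\le Cn^{1-\alpha^2}$ in every lane. So by (2.6), w.o.p.
$$\tilde A(t,0,0)\le R^{1-\beta}\qquad\text{for }0\le t\le n.\tag{6.3}$$

We claim that, for $0\le t\le n$ and $R'\le n/2$,
$$\mathsf m(R',n)-n^{-10}\le\mathbb E\tilde a(t;-2R',-R',0)\le\mathsf m(R',16n)+n^{-10}.\tag{6.4}$$
On $G_n(t,0)$, the inclusion (6.2) shows that no lane with $|y|\le\sqrt n\log n$ was emptied. Locality and stationarity then give the lower bound. For the upper bound, an $\tilde a$-particle in lane $0$ w.o.p. comes from a lane $|y|\le\sqrt n\log n$ in which $G_{4n}(0,y)$ holds. By (6.2), $G_{16n}(t,0)$ then holds as well.

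In particular, $\mathsf m(R,LR)\le C_LR^{1-\beta}$.

*Step 2: balancing the flux at two distances.* Choose a smooth $\varphi$, supported in $[-2\Gamma,-1/2]$, such that

- $\varphi'\le2/\Gamma$ on $[-2\Gamma,-\Gamma]$;
- $\varphi'\le0$ on $[-\Gamma,\infty)$;
- $\varphi'\le-1/2$ on $[-2,-1]$.

Choose a smooth $\vartheta$ with $\mathbf 1_{[4,5]}\le\vartheta\le\mathbf 1_{[3,6]}$. By (6.3), Proposition 5.1 applies to $\tilde\eta$ at scale $R$, with
$$Q=[0,7\Gamma/\delta]\times[-4\Gamma,-1/4],\qquad\Lambda(t,r)=\vartheta\big((\delta t-r)/\Gamma\big)\varphi(r).$$
The boundary terms vanish, and $\partial_t\Lambda+\delta\partial_r\Lambda=\delta\vartheta\varphi'$. Compare the positive and negative parts of this function, using (6.4). This gives
$$\mathsf m(R,LR)\le\frac{40}\Gamma\,\mathsf m(\Gamma R,L\Gamma R)+C_LR^{-\beta/50}\sup_{R/8\le R'\le4\Gamma R}\mathsf m(R',128LR')+C_L\mathsf e_\beta(R).$$

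*Step 3: iteration.* Suppose that $\mathsf m(R,LR)\le C_LR^\theta$ for all $L$, where $\theta\le1-\beta$. Iterate the first term of the last display. The series converges by the choice of $\Gamma$, and we get
$$\mathsf m(R,LR)\le C'_L\big(R^{\theta-\beta/50}+\mathsf e_\beta(R)\big)\qquad\text{for all }L.$$
Starting from $\theta=1-\beta$, finitely many repetitions prove the lemma. ∎

*Proof of Proposition 6.1.* Fix $Z_0\ge1$. On $\{Z\le Z_0\}$, the event $G_n(t,y)$ holds whenever $t\le0$ and $n\ge R_0:=(Z_0+|t|^{1/2}+|y|)^2$. Use Lemma 6.2 for distances up to $R_0$, and Lemma 6.3 on the dyadic intervals beyond $R_0$. We obtain
$$\mathbb E[m_{2C_1T}(t,y);Z\le Z_0]\le C_{Z_0}(1+|t|+|y|^2)^{1-\alpha}+CT^\beta\mathbf 1_{d=2}.\tag{6.5}$$
By symmetry, after adjusting $\alpha$ and enlarging $Z$, the same bound holds for $b(t;0,2C_1T,y)$.

At time $-T$, replace $\eta$ by $\eta^-$ on $\{x\le-C_1T\}$ and by $\eta^+$ on $\{x>C_1T\}$. By locality, during $[-T,0]$ the masses $A(t,0,y)$ and $B(t,0,y)$ of the new sandwich are w.o.p. bounded by the quantities just estimated. In particular, its height difference satisfies $N(0,0,0)=o(\sigma(T))$ in probability.

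Apply Proposition 3.1 to the new sandwich on $[-T,0]$. By (2.1) and (6.5), the bracket of $\tilde M$ has expectation on $\{Z\le Z_0\}$ at most
$$C_{Z_0}\int_0^T(1+h)^{-k/2-\alpha}\,dh+CT^\beta\mathbf 1_{d=2}=o(\sigma(T)^2).$$
Since $Z_0$ is arbitrary, $\tilde M=o(\sigma(T))$ in probability.

Therefore $M/\sigma(T)$ differs by $o(1)$, in probability, from a function of the data at time $-T$. This contradicts Proposition 3.1(3). ∎

### 6.3 The classification

*Proof of Theorem 1.1.* The listed measures are ergodic under translations in $y$, so they are extreme. For the converse, let $\mu$ be extreme. In Steps 1–4 we use the basic coupling of (F4).

*Step 1: a comparison criterion.* Let $\mu'$ also be extreme. Suppose that some homogeneous coupling of $\mu$ and $\mu'$ satisfies
$$\lim_{t\to\infty}\limsup_{n\to\infty}\frac1n\sum_{|x|\le n}\mathbb P(\eta_t(x,0)\ne\eta'_t(x,0))=0.\tag{6.6}$$
An annihilation at a given edge during $[t,T]$ uses a discrepancy that was within distance $CT$ at time $t$, up to a negligible event. By homogeneity and (6.6), the expected number of annihilations there by time $T$ is $o(T)$.

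By (F4), a Cesàro limit in time is thus supported on ordered pairs. Conditioning on either order preserves stationarity and homogeneity. By extremality it also preserves the marginals. Hence $\mu\le\mu'$ or $\mu'\le\mu$.

*Step 2: monotonicity in $x$.* We check (6.6) for the initial coupling $(\eta,S_1\eta)$. First take $\eta\sim\nu_\rho$. By (F4), the discrepancy density decreases to zero, since translation-invariant ordered configurations with equal densities coincide. The convergence is uniform in $\rho$ by Dini's theorem.

For $\eta\sim\mu$, the spatial Cesàro limits of $\mu$ are mixtures of Bernoulli measures, so (6.6) follows from the Feller property. Thus $S_x\mu$ is monotone in $x$, and it has limits as $x\to\pm\infty$.

*Step 3: the limits are Bernoulli.* The larger limit is a mixture of Bernoulli measures. Let $\rho$ be the infimum of the support of its mixing measure. Take an ordered, stationary, homogeneous coupling of $\mu$ with this limit, and condition the upper configuration to have density at most $\rho+\epsilon$. By extremality, the lower marginal remains $\mu$. Hence $\mu\le\nu_\rho$, and the larger limit equals $\nu_\rho$. The smaller limit is treated in the same way.

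Write $\nu_{\rho_\pm}$ for the limits at $\pm\infty$. If they agree, then $\mu$ is Bernoulli. Otherwise, constancy of the mean current gives $\rho_-+\rho_+=1$.

*Step 4: decreasing and blocking profiles.* Suppose that $\rho_->1/2$, and take a stationary homogeneous coupling of $\mu$ with $\nu_{1/2}$. Because of annihilation, the mean current of positive discrepancies is nonincreasing in $x$. By (F4), its limits are $j(\rho_-)-j(1/2)<0$ at $-\infty$ and $0$ at $+\infty$. This is a contradiction.

Suppose that $\rho_-=0$. Then (6.6) holds for every $\mu'=\pi_h$. The sets $\{h:\mu\le\pi_h\}$ and $\{h:\mu\ge\pi_h\}$ are closed and cover $\mathbb R$. Both are nonempty, because $\mu\notin\{\nu_0,\nu_1\}$. So they intersect, and $\mu=\pi_h$ for some $h$.

*Step 5: the remaining case.* If $0<\rho_-<1/2$, then $\nu_{\rho_-}\le\mu\le\nu_{\rho_+}$. Run an ordered triple with these marginals under the coupling of Section 2.2, and average it over transverse translations and time. A limit point is a sandwich of the kind excluded by Proposition 6.1. ∎

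## 7 Fluctuations of the shock location

In this section, $\beta=\gamma/20$, $m=n^{1-\beta}$, and $\tau_*(n)=\tau\sqrt{\log n}$.

### 7.1 The width of the shock

**Lemma 7.1.** *Consider a homogeneous $n$-confined sandwich with $N(0,-m,y)\le0$ for all $y$. For large $n$,*
$$\mathbb EA(\tau_*,-n^{1-\beta/2},0)\le\begin{cases}n^\beta,&d=2,\\n^{-\beta/100},&d=3.\end{cases}$$

*Proof.* Write $\bar A(t,r)=\mathbb EA(t,r,0)$. By Proposition 4.2, w.o.p.
$$A(t,-m,0)\le n^{1-\gamma/9}\le m^{1-\beta}\qquad\text{for }\tau\le t\le\tau\log n.$$
By locality there is $C_1\ge1$ such that $\bar A(t,-R)\le n^{-10}$ when $R>C_1t$ and $t\ge\tau$.

Put $\iota=1/(4C_1)$. Let $2m\le R\le C_1t$ and $2\tau\le t\le\frac12\tau\log n$. Apply Proposition 5.1 at scale $R$ on the rectangle $|t'-t|\le2\iota R$, $-2R\le r\le-R/2$. Use a test function of $r-\delta(t'-t)$ that decreases from $1$ at $-R$ to $0$ at $-R+\iota\delta R/2$. This gives
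$$\bar A(t,-R)\le\bar A\big(t-\iota R,-(1+\iota\delta/2)R\big)+CR^{-\beta/50}\sup_{t/2\le t'\le2t}\bar A(t',-R/2)+C\mathsf e_\beta(R).$$

Iterate the first term until $R>C_1t$, which takes $O(\log n)$ steps. The quantity $t+2R/\delta$ is conserved, so $t$ decreases by at most a constant factor. Hence, for $R\ge m$ and $t$ comparable to $\tau_*$,
$$\bar A(t,-2R)\le n^{-\beta/60}\sup_{t/C\le t'\le Ct}\bar A(t',-R)+n^{-\beta/60}+n^{\beta/2}\mathbf 1_{d=2}.$$
Apply this $i=\lceil120/\beta\rceil$ times, starting from $\bar A(t,-m)\le n$. Since $2^im\le n^{1-\beta/2}$ for large $n$, the lemma follows. ∎

For step data, define
$$W_T(n)=\sup_{t\le T}\mathbb E[A(t,-n,0)+B(t,n,0)].$$
This is finite by locality.

**Proposition 7.2.** *With $\sigma=\sigma(T)$, we have $W_T(0)=o(\sigma^2)$ and $W_T(\sigma^{1+2\beta})=o(\sigma)$ as $T\to\infty$.*

*Proof.* Let $\Sigma=1+\sigma^2+W_T(0)$. Since $N(0,0,\cdot)=0$, Proposition 3.1 gives $\mathbb EN(t,0,0)^2\le C\Sigma$ for $t\le T$. Also, $N(t,0,0)-N(t,-m,0)\ge\delta m/2$ except with probability $Ce^{-cm}$. Therefore
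$$\mathbb EN(t,-m,0)^+\le C\Sigma/m.$$

Let $\tau_*(n)\le t\le T$, and put $t_0=t-\tau_*(n)$. We modify $\eta_{t_0}$ in two stages. First replace it by $\eta^-$ where $x-vt_0\le-n$, and by $\eta^+$ where $x-vt_0>n$. Then, in each lane, delete the leftmost $a$-particles until $N(t_0,-m,y)\le0$.

The expected number of sites changed per lane is at most $2W_T(n)+C\Sigma/m$, and Lemma 7.1 applies to the resulting sandwich. By contraction and the symmetric argument for $B$,
$$W_T(n^{1-\beta/2})\le4W_T(n)+C\Sigma n^{-(1-\beta)}+Cn^{-\beta/300}+Cn^\beta\mathbf 1_{d=2}.\tag{7.1}$$
It remains to justify (7.1) for the times $t<\tau_*(n)$. Locality handles $t\le\sqrt n$. For larger $t$, write $t=\tau_*(n')$ with $n^{1/3}\le n'\le n$, and apply Lemma 7.1 directly to the step data.

Iterate (7.1) along $n_{i+1}=n_i^{1/(1-\beta/2)}$ until $n_i\ge T^{3/2}$, where $W_T(n_i)\le Ce^{-n_i}$. The scales grow doubly exponentially, which absorbs the factors $4^i$. If $d=2$, we start from $n\ge T^{1/8}$, so the number of steps is bounded. This gives
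$$W_T(n)\le C\Sigma n^{-(1-\beta)}+C+CT^{2\beta}\mathbf 1_{d=2}.\tag{7.2}$$

Use $W_T(0)\le2n+2+W_T(n)$ with $n=\Sigma^{1/(2-\beta)}$. Then
$$W_T(0)\le C\Sigma^{1/(2-\beta)}+CT^{2\beta}\mathbf 1_{d=2}.$$
It follows that $\Sigma\le C\sigma^2$ and $W_T(0)=o(\sigma^2)$. The second claim follows from (7.2), since $(1+2\beta)(1-\beta)>1$. ∎

### 7.2 The limit theorems

*Proof of Theorem 1.3.* By Propositions 3.1(2) and 7.2, $\mathbb E\tilde M^2=o(\sigma^2)$. So the variables $N(T_i,0,y_i)/(\delta\sigma)$ are bounded in $L^2$ and have the Gaussian limits of Proposition 3.1(4). By (2.3) and monotonicity of $N$ in $r$,
$$X_{T_i}(y_i)-vT_i=-N(T_i,0,y_i)/\delta+o(\sigma)\qquad\text{in probability}.$$
Parts (1)–(3) now follow from the local central limit theorem applied to $c_{ij}$. In the same way, $X_T(y)-X_T(0)=o(\sigma)$ in probability for each fixed $y$.

For part (4), let $n=\sigma^{1+2\beta}$. Then $n^{1-\gamma/9}=o(\sigma)$ and $\tau=o(T)$. At time $T-\tau$, make the first of the two modifications above. Its cost is at most $W_T(n)=o(\sigma)$ per lane. For fixed $r$, Proposition 4.2 and contraction give
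$$\mathbb EA(T,r\sigma,0)\le\mathbb EN(T-\tau,r\sigma,0)^++o(\sigma).$$
The variables $N(T-\tau,r\sigma,0)/\sigma$ and $N(T,r\sigma,0)/\sigma$ are bounded in $L^2$ and have the same limit law. Since $\min\{A,B\}=A-N^+$, we conclude that
$$\mathbb E\min\{A,B\}(T,r\sigma,0)=o(\sigma).$$

This minimum changes by at most one when the cut moves by one site, and $(X_T(0)-vT)/\sigma$ is tight. So the minimum is also $o(\sigma)$ in probability at the cut $X_T(0)$. There $A=B$, which proves (4). ∎

*Proof of Theorem 1.4.* Let $F$ be an increasing local function. Consider the average of $F(S_x\eta_T)$ over $x-vT\in[r\sigma,(r+\epsilon)\sigma]$. We use Theorem 1.3(4), the agreement of $X_T(y)$ in nearby lanes, and the law of large numbers for $\eta_T^\pm$. Up to $o(1)$ in probability, this average equals

- $\nu_{\rho_+}[F]$ when $X_T(0)-vT<(r-\epsilon)\sigma$;
- $\nu_{\rho_-}[F]$ when $X_T(0)-vT>(r+2\epsilon)\sigma$.

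Its expectation is therefore $(1-\Phi(r))\nu_{\rho_-}[F]+\Phi(r)\nu_{\rho_+}[F]+O(\epsilon)+o(1)$. The same holds for the window $[(r-\epsilon)\sigma,r\sigma]$.

Since the dynamics preserves order, $\mathbb EF(S_x\eta_T)$ is nondecreasing in $x$. Its value at $\lfloor vT+r\sigma\rfloor$ thus lies between the two averages. Let $\epsilon\downarrow0$. Increasing local functions determine convergence, so the proof is complete. ∎

## A Technical lemmas

*Proof of Lemma 2.1.* By locality, we may replace the process in a box by the process on a somewhat larger torus $\mathbb T$ with the same interior clocks. Indeed, discrepancies are then created only at the boundary. Every configuration has $\nu_{1/2}$-probability $2^{-|\mathbb T|}$. So (F1) implies that, from any initial configuration, with probability at least $1-e^{-|\mathbb T|}$,
$$\int_0^tV(\omega_{t'})\,dt'\le2|\mathbb T|+t\sup_\mu\{\mu[V]-c_*\mathcal D(\mu)\}.\tag{A.1}$$

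*Step 1: one exclusion process.* Let $\omega^\square(z)$ be the block average of side $\ell_0$, and put
$$R_z(\omega)=\omega(z)\omega(z+e)-\omega^\square(z)^2.$$
Let $E$ be a cube of side $\ell_1=n^{1/20}$ in a torus of side $C\ell_1$. Two distinct sites of the block can be moved to $(z,z+e)$ by $O(\ell_0)$ nearest-neighbor transpositions, chosen covariantly in $z$. Hence
$$\Big|\mu\Big[\sum_{z\in E}R_z\Big]\Big|\le C\ell_0\sqrt{|\mathbb T|\mathcal D(\mu)}+C|\mathbb T|\ell_0^{-d}.$$
Take $V=\pm(\ell_0\sqrt{\ell_1})^{-1}\sum_ER_z$ and $t=\ell_1$ in (A.1). W.o.p., the space-time average of $R_z$ is $O(\ell_0/\sqrt{\ell_1}+\ell_0^{-d})=O(n^{-0.015})$.

*Step 2: the maximum and the minimum.* Consider a space-time cube of side $\ell_2=n^{1/10}$. By locality, w.o.p. at most $C\ell_2^d$ annihilations occur in its spatial double.

Divide time into intervals of length $\ell_1$. On each interval, compare $\eta\vee\xi$ with the exclusion process that starts from the same configuration. Each annihilation creates at most one discrepancy between them. The two therefore differ on a fraction $O(\ell_1/\ell_2)$ of the cube. So the conclusion of Step 1 holds on this cube for $\eta\vee\xi$, and likewise for $\eta\wedge\xi$.

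*Step 3: local ordering.* Let $\zeta_\pm$ be the block averages of $(\eta-\xi)^\pm$, and let $O_z$ indicate opposite discrepancies at $z$ and $z+e$. Then
$$R_z(\eta\vee\xi)+R_z(\eta\wedge\xi)-R_z(\eta)-R_z(\xi)=O_z-2\zeta_+\zeta_-.$$
The integral of $\sum_zO_z$ is the compensator of the number of annihilations. So the average of $O_z$ is $O(1/\ell_2)$ w.o.p., and the average of $\zeta_+\wedge\zeta_-$ is $O(n^{-0.0075})$.

Now $\zeta_\pm=(u-\xi^\square)^\pm+\zeta_+\wedge\zeta_-$, and $|\xi^\square-\lambda|\le\varepsilon$ w.o.p. Hence the average of $|\omega^\square-U|$ is $O(\varepsilon)$ for all four processes. Together with the bounds on $R_z$, this proves (1).

*Step 4: two blocks.* If $F$ is invariant under exchanging the values at $z'$ and $z''$, then Cauchy–Schwarz gives
$$|\mu[(\eta(z')-\eta(z''))F]|\le\mu[F^2]^{1/2}\,\mathcal D_{z',z''}(\mu)^{1/2}.$$
Suppose that the blocks at $z$ and $z+w$ are disjoint. Expand one factor of $(u(z)-u(z+w))^2$ as an average of the differences $\eta(z')-\eta(z'+w)$. Remove the corresponding term from the other factor, and apply the last inequality. This bounds $\mu[(u(z)-u(z+w))^2]$ by $C\ell_0^{-d}$, plus $C$ times the block average of $\mathcal D_{z',z'+w}(\mu)$.

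Write each exchange as a product of $O(|w|)$ nearest-neighbor exchanges. We obtain
$$\mu\Big[\sum_z(u(z)-u(z+w))^2\Big]\le C|\mathbb T|\ell_0^{-d}+C|w|^2\mathcal D(\mu).$$
Apply (A.1) to $c|w|^{-2}$ times this sum, with $t=2\tau$, on a torus of length $C\tau$ and transverse side $\sqrt\tau\log^3n$. This gives (2). Overlapping blocks are compared through a third block at distance $O(\ell_0)$. ∎

For the last lemma, let $\eta$ be an exclusion process with any initial law, and fix $\rho\in(0,1)$. Let $V_i=z_0+[-i,i)^d$. Let $H_i(t)$ be the entropy, relative to $\nu_\rho$, of the law of $\eta_t$ in $V_i$, and let $D_i(t)$ be the value of $\mathcal D$ at this law. Both increase with $i$, by convexity.

**Lemma A.1.** *Fix $c>0$. Let $i_0=cn$, $t_0\ge2i_0$, and $\ell=\sqrt n/\log^2n$. Tile $\mathbb Z^d$ by cubes $E$ of side $\ell$, with a corner at $z_0$, and put*
$$\mathcal G(t)=\sum_{E\subset V_{3i_0}}\big(\ell^d\,\mathbb E(\eta_t^E-\rho)^2+\log n\big).$$
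*Then*
$$\int_{|t-t_0|\le i_0}(H_{i_0}+nD_{i_0})\,dt\lesssim\int_{|t-t_0|\le2i_0}\mathcal G\,dt.$$

*Proof. Step 1: entropy flux.* Let $\varphi$ be the density, with respect to $\nu_\rho$, of the marginal in $V_i$. By mixing the initial law with a small multiple of $\nu_\rho$, we may assume that $\varphi>0$.

The marginal solves a forward equation in which each outside neighbor $z'$ acts as a reservoir of density $\varrho_{z'}=\mathbb E[\eta_t(z')\mid\eta_t|_{V_i}]$. If every $\varrho_{z'}$ is replaced by $\rho$, then $\nu_\rho$ is invariant. Let $\mathsf c$ and $\mathsf c_0$ denote the transition rates of these two dynamics, and let $\varphi'$ be the value of $\varphi$ after a transition. Then
$$\partial_tH_i=\sum_{\text{transitions}}\nu_\rho\big[\mathsf c\,\varphi\log(\varphi'/\varphi)-\mathsf c_0(\varphi'-\varphi)\big].$$

For an interior transition, the integrand is at most $-\mathsf c_0(\sqrt{\varphi'}-\sqrt\varphi)^2$. For a boundary transition, maximizing over $\varphi'$ bounds it by
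$$\varphi\,(\mathsf c-\mathsf c_0)^2/\mathsf c_0\le C\varphi\,(\varrho_{z'}-\rho)^2.$$
The chain rule, superadditivity, and Pinsker's inequality give $\sum_{z'}\mathbb E(\varrho_{z'}-\rho)^2\le H_{i+1}-H_i$. Hence
$$\partial_tH_i+c'D_i\le C(H_{i+1}-H_i).\tag{A.2}$$

*Step 2: entropy and block averages.* Suppose first that $\ell$ divides $i$, and condition on the particle numbers in the cubes $E$. By (F3) and tensorization, the conditional entropy is at most $C\ell^2D_i$.

Under $\nu_\rho$, each possible value $u$ of $\eta^E$ has probability at least $(\ell^d+1)^{-1}e^{-C\ell^d(u-\rho)^2}$. So the relative entropy of the particle numbers is at most $C\mathcal G$. Rounding a general $i\le2i_0$ up to a multiple of $\ell$, we get
$$H_i\le C\ell^2D_{i+\ell}+C\mathcal G.\tag{A.3}$$

*Step 3: absorption.* For $|t-t_0|\le2i_0$ and $i_0\le i\le2i_0$, use the weight
$$\exp\Big(-\frac{\log^2n}n\big[(|t-t_0|-i_0)^++i-i_0\big]\Big).$$
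Let $\mathbf H$ and $\mathbf D$ be the weighted sums of $H_i$ and $D_i$, integrated in time. The weight is superpolynomially small at the ends of the time interval and near $i=2i_0$. Integration and summation by parts in (A.2), together with (A.3), therefore give
$$\mathbf D\le C\frac{\log^2n}n\,\mathbf H+n^{-10},\qquad\mathbf H\le C\ell^2\mathbf D+Cn\int\mathcal G\,dt.$$
Since $\ell^2(\log^2n)/n\to0$, it follows that $\mathbf H+n\mathbf D\lesssim n\int\mathcal G\,dt$. For $|t-t_0|\le i_0$, the weights have sum at least $c''n/\log^2n$. Monotonicity in $i$ completes the proof. ∎
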